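\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}\newcommand{\cB}{\mathcal B}
\newcommand{\sA}{\mathsf A}\newcommand{\sL}{\mathsf L}\newcommand{\sR}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\id}{id}
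\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\re}{Re}

\title[Logarithmic Sobolev inequalities from coarse Ricci curvature]
{Logarithmic Sobolev inequalities from\\ the coarse Ricci curvature of quantum channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Gao and Rouz\'e showed that an average of conditional expectations with positive coarse Ricci curvature satisfies a transportation cost inequality. For heat-bath samplers of quantum spin systems on graphs of polynomial growth, we prove that the same curvature bound implies a logarithmic Sobolev inequality with a constant independent of the number of spins. Approximate tensorization and entropy contraction of optimal order follow, which gives a quantum lattice version of the Peres--Tetali conjecture. We obtain the logarithmic Sobolev inequality and entropy decay also for non-commuting Hamiltonians, at any temperature, for every quasi-local KMS-symmetric sampler that satisfies the quantum Dobrushin--Shlosman condition. Finally, we give a sharp form of the transportation cost inequality itself.
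\end{abstract}
\maketitle

\section{Introduction}
Following Ollivier \cite{Oll}, a Markov chain on a metric space has coarse Ricci curvature at least $\kappa$ if one step contracts the Wasserstein $1$-distance by the factor $1-\kappa$. This can often be checked by a local computation, and it has global consequences, such as a spectral gap and a transportation cost inequality \cite{ELL}. Peres and Tetali conjectured that it also forces the relative entropy to decay at a comparable rate (see \cite{ELL}). In full generality this is false, as M\"unch showed \cite{Mun}. It holds under an additional sectional curvature condition \cite{CMS}. For classical spin systems, entropy decay also follows when mixing or contraction is assumed under all boundary conditions \cite{SZ,BCC}.

Gao and Rouz\'e \cite{GR} extended Ollivier's notion to quantum channels. Their transportation cost theorem \cite[Section 4.3]{GR} (see also \cite{DR}) concerns an average $\cP=\frac1n\sum_aE_a$ of conditional expectations, with invariant algebra $\cN$. If $\cP$ has curvature at least $\kappa$ for a cost $\cT$ which satisfies the triangle inequality and $\cT(\rho,\rho\circ E_a)\le C\|\rho-\rho\circ E_a\|_1$, then
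\begin{equation}\label{eq:GR}
\cT(\rho,\rho\circ E_\cN)\le\frac{C}{1-(1-\kappa)^n}\sqrt{2n\,D(\rho\|\rho\circ E_\cN)}\,.
\end{equation}
The principal examples are Gibbs samplers on $n$ spins, with the quantum Wasserstein distance of \cite{DMTL} and curvature of order $1/n$.

Curvature bounds are now available for non-commuting Hamiltonians. Bakshi, Liu, Moitra and Tang \cite{BLMT} treated high temperatures, and Kim \cite{Kim} treated spin chains at all temperatures. Rouz\'e and Stilck Fran\c ca \cite{RF} formulated a quantum Dobrushin--Shlosman condition and verified it for chains and for quantum perturbations of strongly mixing classical models. They left open whether functional inequalities follow from it.

Size-independent entropy decay has so far been obtained by other means. For commuting models it has been derived from spatial mixing in several cases (see e.g.\ \cite{KACR,SCG}). For non-commuting models, Chen, Ding and Lu \cite{CDL} proved logarithmic Sobolev inequalities for the Gaussian KMS sampler in one dimension and at high temperature, by transporting the inequality along a path that starts at infinite temperature. Gao, Guo and Wang \cite{GGW} proved a complete modified logarithmic Sobolev inequality in one dimension.

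In this paper we derive these inequalities from curvature at the given temperature. Let $\sigma$ be the Gibbs state of a bounded finite-range interaction on a graph of polynomial growth. Our main result, Theorem \ref{thm:main}, is the logarithmic Sobolev inequality
\begin{equation}\label{eq:LSI}
\alpha\,D(\rho\|\sigma)\le\sum_{a}\cE_a(\sqrt\rho)\qquad\text{for all states }\rho,
\end{equation}
where $\cE_a$ is the Dirichlet form of the update at the site $a$ and $\alpha>0$ does not depend on $n$. It holds in two situations. The first is that of \eqref{eq:GR}: the updates are heat-bath conditional expectations and $\cP$ has curvature of order $1/n$. Nothing is assumed about subsystems or boundary conditions, and we obtain
\begin{equation}\label{eq:AT}
\alpha\,D(\rho\|\sigma)\le\sum_aD(\rho\|\rho\circ E_a),\qquad
D(\rho\circ\cP\|\sigma)\le\Big(1-\frac\alpha n\Big)D(\rho\|\sigma).
\end{equation}
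The order $1/n$ is optimal already for product states. The second situation is that of arbitrary quasi-local KMS-symmetric updates satisfying the condition of \cite{RF}. This answers the question raised there for bounded interactions. We also sharpen \eqref{eq:GR} itself to $C\sqrt{2D/\kappa}$.

The proof studies a state that violates \eqref{eq:LSI} as much as possible. This strategy goes back to Rothaus \cite{Rot} and was combined with curvature in \cite{CMS,SY}. Those arguments bound the Lipschitz constant of the logarithm of the optimizer by a pointwise comparison, which is not available for matrices. We use instead a chain rule showing that the components of the \emph{gradient} of the optimizer are again almost optimal. Curvature allows us to remove their Dirichlet energy from a large ball at a bounded cost in entropy, and this leads to a contradiction when $\alpha$ is small.

Section \ref{sec:prelim} fixes the setting and collects properties of Dirichlet forms. Section \ref{sec:main} states the main theorem, derives its entropic consequences and proves the sharp transportation cost inequality. In Section \ref{sec:forget} we show that curvature makes the dynamics in a ball forget changes at its center, and in Section \ref{sec:LSI} we deduce \eqref{eq:LSI} from this property. Section \ref{sec:ex} contains examples and the questions that remain open.

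\section{Preliminary}\label{sec:prelim}
\subsection{Spin systems and Gibbs samplers}
Let $V$ be the vertex set of a finite connected graph and $n=|V|$. We assume that the closed balls satisfy $|B(i,r)|\le v(r)$ for a fixed polynomial $v$ with non-negative integer coefficients. For $X\subset V$ let $\cH_X=(\mathbb C^d)^{\otimes X}$, and regard $\cM_X=\cB(\cH_X)$ as a subalgebra of $\cM=\cM_V$. The normalized partial trace over $X$ is denoted by $\tau_X:\cM\to\cM_{V\setminus X}$. We absorb the inverse temperature in the Hamiltonian and put
\[
\sigma=\frac{e^{-H}}{\Tr e^{-H}},\qquad H=\sum_{i\in V}h_i,\qquad h_i=h_i^*\in\cM_{B(i,r_0)},\quad\|h_i\|\le J,
\]
with an integer $r_0\ge1$. The terms $h_i$ need not commute.

A channel is a unital completely positive map $\Theta$. Its trace adjoint acts on densities, and we write $\Theta^\dagger\rho=\rho\circ\Theta$. A channel is \emph{supported in $X$} if it is the tensor product of a channel on $\cM_X$ with the identity. Norms of maps on $\cM$ refer to the operator norm. The relative entropy is $D(\rho\|\omega)=\Tr\rho(\log\rho-\log\omega)$.

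\begin{definition}
Fix a non-increasing function $\zeta$ that decays faster than every power. A \emph{Gibbs sampler} is a family of channels $(\Phi_a)_{a\in V}$ such that
\begin{itemize}
\item[(i)] $\Phi_a$ is KMS-symmetric: $\Phi_a^\dagger(\sigma^{1/2}x\sigma^{1/2})=\sigma^{1/2}\Phi_a(x)\sigma^{1/2}$;
\item[(ii)] for each integer $r\ge0$ there is a channel $\Phi_a^r$ supported in $B(a,r)$ with $\|\Phi_a-\Phi_a^r\|\le\zeta(r)$.
\end{itemize}
It is a \emph{heat-bath sampler} if each $\Phi_a=E_a$ is a $\sigma$-preserving conditional expectation onto an algebra $\cN_a$ with $\cM_{V\setminus B(a,r_0)}\subset\cN_a\subset\cM_{V\setminus\{a\}}$.
\end{definition}

Such conditional expectations are automatically KMS-symmetric and supported in $B(a,r_0)$. We write
\[
\cP=\frac1n\sum_{a\in V}\Phi_a,\qquad \cL_S=\sum_{a\in S}(\Phi_a-\id)\quad(S\subset V).
\]
The channel $e^{t\cL_S}$ is the expectation of a time-ordered product in which each $\Phi_a$, $a\in S$, occurs at the points of an independent Poisson process of rate one on $[0,t]$. We call the factors \emph{gates}.

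Throughout, a \emph{constant} depends only on $d,v,r_0,J,\zeta$ and on the curvature bound $\kappa$ below. The notation $t^{O(1)}$ stands for a quantity bounded by $Ct^C$ with a constant $C$. The notation $O(t^{-\infty})$ stands for a quantity bounded by $C_kt^{-k}$ for every $k$ and all $t\ge1$, with constants $C_k$.

\subsection{Lipschitz constant and curvature}
For self-adjoint $x$ let
\[
\osc_i(x)=\min_{y\in\cM_{V\setminus\{i\}}}\|x-y\|=\max_{\delta\in\mathcal D_i}\Tr(\delta x),\qquad\|x\|_\otimes=\max_i\osc_i(x),
\]
where $\mathcal D_i=\{\delta=\delta^*:\Tr_i\delta=0,\ \|\delta\|_1\le1\}$. We use the same notation in the presence of an auxiliary tensor factor. Up to normalization, the distance dual to $\|\cdot\|_\otimes$ is the Wasserstein distance of \cite{DMTL}, called the Ornstein distance in \cite{GR}.

A channel whose support avoids $i$ does not increase $\osc_i$. Moreover $\|x-\tau_Xx\|\le2\sum_{j\in X}\osc_j(x)$. Channels $\Theta,\Theta'$ supported in $X$ fix $\tau_Xx$, so
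\begin{equation}\label{eq:loc}
\|\Theta x-\Theta'x\|\le2\|\Theta-\Theta'\|\sum_{j\in X}\osc_j(x).
\end{equation}
The \emph{curvature of a channel $\Theta$ in the direction $i$} is
\[
\kappa_i(\Theta)=1-\sup\{\osc_i(\Theta x):x=x^*,\ \|x\|_\otimes\le1\}.
\]
By duality, $\min_i\kappa_i(\Theta)$ is the coarse Ricci curvature of $\Theta$, taken over all pairs of states. By convexity, $\kappa_i(\cP)\ge\frac1n\sum_a\kappa_i(\Phi_a)$. If $\cP$ has curvature at least $\kappa/n$, then expanding $e^{t\cL_V}=e^{-nt}e^{nt\cP}$ gives
\begin{equation}\label{eq:global}
\|e^{t\cL_V}x\|_\otimes\le e^{-\kappa t}\|x\|_\otimes .
\end{equation}

\subsection{Dirichlet forms and their gradients}
Let $L_2$ be $\cM$ with the Hilbert--Schmidt inner product, viewed as a tensor product over the sites. Define
\[
\sA_a\chi=\chi-\sigma^{1/4}\Phi_a(\sigma^{-1/4}\chi\sigma^{-1/4})\sigma^{1/4},\qquad
\cE_a(\chi)=\langle\chi,\sA_a\chi\rangle,\qquad\cI_a(\omega)=\cE_a(\sqrt\omega)
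\]
for $\chi\in L_2$ and $\omega\ge0$. A subscript $S\subset V$ indicates a sum over $a\in S$. The operator $\sA_a$ is self-adjoint and similar to $\id-\Phi_a$, so $0\le\sA_a\le2$. It preserves self-adjoint matrices and annihilates $\sqrt\sigma$.

Write $\Phi_a(x)=\sum_kK_k^*xK_k$ and $\widetilde K_k=\sigma^{-1/2}K_k\sigma^{1/2}$. KMS symmetry says that also $\Phi_a(x)=\sum_k\widetilde K_kx\widetilde K_k^*$. Hence $\sL\chi=(K_k\chi)_k$ and $\sR\chi=(\chi\widetilde K_k)_k$ are isometries. With the modular operator $\Delta\chi=\sigma\chi\sigma^{-1}$, acting componentwise, put
\[
Q_a(s)=\Delta^{is}(\sL-\sR)\Delta^{-is},\qquad d\mu(s)=\frac{ds}{\cosh2\pi s}.
\]
The \emph{gradient} $T_a\chi$ is the function $s\mapsto Q_a(s)\chi$, with the norm $\|\cdot\|_\mu$ of the vector-valued space $L_2(\mu)$.

Call an operator from $L_2$ to $L_2\otimes\cK$ \emph{localized at $a$} if its norm is bounded by a constant and its commutators with left and right multiplications by unitaries of $\cM_{V\setminus B(a,r)}$ have norm $O(r^{-\infty})$. Averaging over these unitaries shows that it is then within $O(r^{-\infty})$ of an operator acting only on the sites of $B(a,r)$. Formulas such as (i) below are known, see \cite[Lemma X.2]{CR} and \cite{CDL}.

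\begin{lemma}\label{lem:grad}
\begin{itemize}
\item[(i)] $\sA_a=T_a^*T_a$.
\item[(ii)] $T_a$ and $\sA_a$ are localized at $a$. In particular $\|[\sA_j,T_a]\|=O(\dist(a,j)^{-\infty})$.
\item[(iii)] The semi-norm $N_a(\chi)=\|Q_a(0)\chi\|+\|Q_a'\chi\|_\mu+\|Q_a''\chi\|_\mu$ satisfies
\[
N_a(\chi)\le Ct\,\cE_a(\chi)^{1/2}+O(t^{-\infty})\|\chi\|_2\qquad(t\ge1).
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) The function $F(z)=\Delta^z\sA_a\Delta^{-z}$ is a finite combination of exponentials $e^{\nu z}$, $\nu\in\mathbb R$. Since $\int e^{i\nu s}d\mu=1/(2\cosh\frac\nu4)$, we have
\[
F(0)=\int\big(F(\tfrac14+is)+F(-\tfrac14+is)\big)\,d\mu(s).
\]
By KMS symmetry, $F(\frac14)\chi=\chi-\Phi_a^\dagger(\chi\sigma^{1/2})\sigma^{-1/2}=(1-\sR^*\sL)\chi$. Also $F(-\frac14)=F(\frac14)^*$. The sum of these two operators is $Q_a(0)^*Q_a(0)$, which proves (i).

(ii) The map $\sL$ commutes with right multiplications. For a unitary $u\in\cM_{V\setminus B(a,r)}$,
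\[
\Big\|\sum_k[K_k,u]^*[K_k,u]\Big\|=\|2-u^*\Phi_a(u)-\Phi_a(u^*)u\|\le2\zeta(r).
\]
So $\sL$ is localized at $a$, and so is $\sR$ by the same computation with $\widetilde K_k$. The group $\Delta^{is}$ is generated by a bounded finite-range interaction on $L_2$. The Lieb--Robinson bound \cite{LR} implies that an operator of norm one acting on $B(a,r/2)$, evolved for a time $|s|\le\sqrt r$, commutes up to $O(r^{-\infty})$ with all unitaries outside $B(a,r)$. Since $\mu(|s|>\sqrt r)=O(r^{-\infty})$, the gradient $T_a$ is localized at $a$. By (i), so is $\sA_a$.

(iii) Write $Q_a(0)$ as a sum over $r$ of operators acting on $B(a,r)$, of norm $O(r^{-\infty})$. For fixed $m$, taking $m$ commutators with $\log\Delta$ multiplies these norms by at most a polynomial in $r$. Hence $\|Q_a^{(m)}(s)\|\le C_m$. The function $f(s)=(\cosh2\pi s)^{-1/2}Q_a(s)\chi$ therefore has Sobolev norms $\|f\|_{H^m(\mathbb R)}\le C'_m\|\chi\|_2$, while $\|f\|_{H^0}^2=\cE_a(\chi)$. By the Leibniz rule and the Sobolev embedding, $N_a(\chi)\le C\|f\|_{H^2}$. Splitting the Fourier transform of $f$ at frequency $\sqrt t$ gives the claim.
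\end{proof}

We also use the Hellinger distance $h(\omega,\omega')=\|\sqrt\omega-\sqrt{\omega'}\|_2$ between states. It contracts under channels, and $h^2$ is at most $\|\omega-\omega'\|_1$ and at most $D(\omega\|\omega')$, see \cite{OP}.

\begin{lemma}\label{lem:I}
\begin{itemize}
\item[(i)] $\cI_a$ is convex and homogeneous, and $\cI_a(\chi\chi^*)+\cI_a(\chi^*\chi)\le2\cE_a(\chi)$ for all $\chi$.
\item[(ii)] If $\omega$ is a state and $\Theta$ is a channel supported outside $B(a,r)$, then $\cI_a(\Theta^\dagger\omega)\le\cI_a(\omega)+O(r^{-\infty})$.
\item[(iii)] If $\omega$ is a state, then $h(\omega,\Phi_a^\dagger\omega)\le\sqrt2\,N_a(\sqrt\omega)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $(1-\sA_a)\chi=\sum_kC_k^*\chi C_k$ with $C_k=\sigma^{-1/4}K_k\sigma^{1/4}$. Convexity is the Wigner--Yanase--Lieb theorem \cite{Lieb}. For a singular value decomposition $\chi=\sum_ps_p|e_p\rangle\langle f_p|$,
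\[
\re\Tr(\chi^*C_k^*\chi C_k)\le\frac12\sum_{p,q}s_ps_q\big(|\langle e_q,C_ke_p\rangle|^2+|\langle f_q,C_kf_p\rangle|^2\big),
\]
and summing over $k$ gives the inequality.

(ii) Let $M_p$ be Kraus operators of $\Theta$ and $\chi_{pq}=M_p\sqrt\omega M_q^*$. Then $\sum\chi_{pq}\chi_{pq}^*=\sum\chi_{pq}^*\chi_{pq}=\Theta^\dagger\omega$, so (i) gives $\cI_a(\Theta^\dagger\omega)\le\sum\langle\chi_{pq},\sA_a\chi_{pq}\rangle$. For an operator $\sA$ acting only on $B(a,r)$ we have $\sum\langle\chi_{pq},\sA\chi_{pq}\rangle=\langle\sqrt\omega,\sA\sqrt\omega\rangle$. Now use Lemma \ref{lem:grad}(ii).

(iii) The row matrices $Y=\sL\sqrt\omega$ and $Z=\sR\sqrt\omega$ satisfy $YY^*=\Phi_a^\dagger\omega$ and $ZZ^*=\omega$. Apply the Araki--Yamagami inequality $\||Y^*|-|Z^*|\|_2\le\sqrt2\|Y-Z\|_2$ \cite{AY}.
\end{proof}

\section{Coarse Ricci curvature and functional inequalities}\label{sec:main}

\begin{theorem}\label{thm:main}
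Let $(\Phi_a)_{a\in V}$ be a Gibbs sampler and let $\kappa>0$. Assume one of the following.
\begin{itemize}
\item[(A)] It is a heat-bath sampler, and $\cP$ has coarse Ricci curvature at least $\kappa/n$.
\item[(B)] $\sum_{a\in V}\kappa_i(\Phi_a)\ge\kappa$ for every $i\in V$.
\end{itemize}
Then the logarithmic Sobolev inequality \eqref{eq:LSI} holds with a constant $\alpha>0$ that depends only on $d,v,r_0,J,\zeta$ and $\kappa$.
\end{theorem}

Condition (B) is the quantum Dobrushin--Shlosman condition of \cite{RF}, see Section \ref{sec:ex}. The theorem follows by combining Proposition \ref{prop:A} or Proposition \ref{prop:B} with Theorem \ref{thm:LSI}.

\subsection{From curvature to entropy contraction}
\begin{corollary}\label{cor:ent}
Under the assumptions of Theorem \ref{thm:main}, for all states $\rho$ and all $t\ge0$,
\[
D(\rho\circ e^{t\cL_V}\|\sigma)\le e^{-\alpha t}D(\rho\|\sigma).
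\]
For a heat-bath sampler, both inequalities in \eqref{eq:AT} hold.
\end{corollary}

We need to compare the Dirichlet form with the entropy production. Such a comparison with universal constants is due to Wang \cite{Wang}, who determined the sharp ones. We include a short proof of the case that we use.

\begin{proof}
By continuity we may take $\rho$ faithful. The function
\[
F(z)=\Tr\big[\sigma^{z/2}\rho^{1-z}\sigma^{z/2}\,\Phi_a(\sigma^{-z/2}\rho^z\sigma^{-z/2})\big]
\]
is analytic and bounded on the strip $0\le\re z\le1$. H\"older's inequality gives $|F|\le1$ on $\re z=0$ and, after using KMS symmetry, on $\re z=1$. So $u=1-\re F$ is a non-negative harmonic function on the strip, with $u(0)=0$ and $u(\frac12)=\cI_a(\rho)$. The map $z\mapsto\tan(\frac\pi4-\frac{\pi z}2)$ sends the strip to the disc, and Harnack's inequality becomes $u(s)\ge\tan(\frac{\pi s}2)u(\frac12)$ for $0<s<\frac12$. Letting $s\to0$,
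\begin{equation}\label{eq:reg}
\Tr\big[(\rho-\Phi_a^\dagger\rho)(\log\rho-\log\sigma)\big]\ge\frac\pi2\,\cI_a(\rho).
\end{equation}
Summing over $a$ and using \eqref{eq:LSI} and Gronwall's lemma proves the first claim.

If $\Phi_a=E_a$, then $\sA_a$ is an orthogonal projection. By \eqref{eq:reg} it annihilates $\sqrt{\rho\circ E_a}$. Hence $\cI_a(\rho)\le h(\rho,\rho\circ E_a)^2\le D(\rho\|\rho\circ E_a)$, which gives the first inequality in \eqref{eq:AT}. The second follows from convexity and the chain rule $D(\rho\|\sigma)=D(\rho\|\rho\circ E_a)+D(\rho\circ E_a\|\sigma)$.
\end{proof}

\subsection{From curvature to a sharp transportation cost inequality}
This subsection needs no lattice and is not used later. As in \cite{GR}, let $\cT(\omega_1,\omega_2)=\sup_{(x,y)\in\cB}\,\omega_1(x)-\omega_2(y)$ be a non-commutative transportation cost. It is non-negative, jointly convex and lower semi-continuous, and it vanishes on the diagonal.

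\begin{proposition}\label{prop:TC}
Let $E_1,\dots,E_n$ be conditional expectations on a finite-dimensional von Neumann algebra that preserve a common faithful state. Let $E_\cN$ be the conditional expectation onto the intersection of their ranges that preserves this state. Suppose that $\cT$ satisfies the triangle inequality and $\cT(\rho,\rho\circ E_a)\le C\|\rho-\rho\circ E_a\|_1$. Suppose also that $\cP=\frac1n\sum_aE_a$ contracts $\cT$ by a factor $1-\kappa\in[0,1)$ on pairs with $\omega_1\circ E_\cN=\omega_2\circ E_\cN$. Then
\[
\cT(\rho,\rho\circ E_\cN)\le C\sqrt{\frac2\kappa\,D(\rho\|\rho\circ E_\cN)}\,.
\]
\end{proposition}
\begin{proof}
We follow the semigroup, as in \cite{OV}. We may take $\rho$ faithful. Let $\rho_t=\rho\circ e^{t(\cP-\id)}$, which converges to $\bar\rho=\rho\circ E_\cN$, and let $w(t)=\cT(\rho_t,\rho_t\circ\cP)$. Expanding the exponential, convexity and the triangle inequality give
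\[
w(t+s)\le e^{-\kappa s}w(t),\qquad\cT(\rho_t,\rho_{t+s})\le s\,w(t).
\]
Hence $\cT(\rho,\bar\rho)\le\int_0^\infty w$, and
\[
\Big(\int_0^\infty w\Big)^2=2\int_0^\infty w(t)\int_t^\infty w(s)\,ds\,dt\le\frac2\kappa\int_0^\infty w^2.
\]
By convexity, Pinsker's inequality and the chain rule,
\[
\frac{w(t)^2}{C^2}\le\frac1n\sum_a\big(D(\rho_t\|\rho_t\circ E_a)+D(\rho_t\circ E_a\|\rho_t)\big)=-\frac d{dt}D(\rho_t\|\bar\rho).
\]
Integration finishes the proof.
\end{proof}

Since $(1-(1-\kappa)^n)^2\le n\kappa$, this implies \eqref{eq:GR}. On the Hamming cube we have $C=\frac12$ and $\kappa=\frac1n$, and we recover Marton's inequality $W_1\le\sqrt{nD/2}$. Slightly biased product measures show that the factor $2$ in the proposition cannot be lowered.

\section{From curvature to local forgetting}\label{sec:forget}

\begin{definition}
A Gibbs sampler \emph{forgets locally} if for all $i\in V$, all integers $t\ge1$, all $S\supset B(i,3t^2)$ and all self-adjoint $x$,
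\[
\osc_i(e^{t\cL_S}x)\le O(t^{-\infty})\,\|x\|.
\]
\end{definition}

If $n$ is bounded by a constant, then $S=V$ for large $t$, and \eqref{eq:global} already gives this property. For large $n$ we must exclude that the contraction at $i$ relies on distant sites.

\subsection{A maximum principle and the removal of a reference system}
Given a self-adjoint $x$ and $\delta\in\mathcal D_i$ with $\Tr(\delta x)=\osc_i(x)$, define the \emph{loss} of a channel $\Theta$ by
\[
\ell(\Theta)=\Tr\big[\delta(x-\Theta x)\big].
\]
It is affine in $\Theta$, and it is non-negative if the support of $\Theta$ avoids $i$.

\begin{lemma}\label{lem:max}
Let $0<\kappa'\le\Lambda$ be constants. Suppose that for all $t$ larger than a constant, all $i$, all $S\supset B(i,t)$ and all $x,\delta$ as above with $\|x\|\le1$,
\begin{equation}\label{eq:LC}
\sum_{a\in S}\ell(\Phi_a)\ge\kappa'm-\Lambda\big(m-\osc_i(x)\big)-O(t^{-\infty})
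\end{equation}
whenever $m>0$ bounds $\osc_j(x)$ for all $j\in B(i,2t)$. Then the sampler forgets locally.
\end{lemma}
\begin{proof}
Let $S\supset B(i,3t^2)$, $\|x\|\le1$ and $x_s=e^{s\cL_S}x$, and let $\eta$ be the error term in \eqref{eq:LC}. The right derivative of $\osc_j(x_s)$ is the maximum of $\Tr(\delta\cL_Sx_s)$ over the optimal $\delta\in\mathcal D_j$. So the functions $u_k(s)=\max_{j\in B(i,2tk)}\osc_j(x_s)$ satisfy, for $0\le k<t$,
\[
u_k(s)\le e^{-\Lambda s}+\int_0^se^{-\Lambda(s-s')}\big((\Lambda-\kappa')u_{k+1}(s')+\eta\big)\,ds'.
\]
Starting from $u_t\le1$, downward induction gives $u_k(s)\le e^{-\kappa's}+\eta/\kappa'+(1-\kappa'/\Lambda)^{t-k}$. Take $k=0$ and $s=t$.
\end{proof}

In \eqref{eq:LC} only the oscillations near $i$ are controlled, so the distant sites act as a reference system. Our hypotheses do not mention reference systems. The next lemma simulates one inside an error-correcting code.

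\begin{lemma}\label{lem:code}
There is $\gamma=\gamma(d)>0$ such that, for every $q\ge1$ and $\eta>0$, the following holds with some $n_0=n_0(d,q,\eta)$. Let $X,F\subset V$ be disjoint, with $i\in X$, $|X|\le q$ and $|F|\ge n_0$. Let $\cK$ be finite-dimensional, and let $x=x^*$ and $\delta\in\mathcal D_i$ act on $\cH_X\otimes\cK$, with $\osc_j(x)\le1$ for $j\in X$. Then there are $x'=x'^*$ and $\delta'\in\mathcal D_i$ on $\cH_{X\cup F}$ with $\|x'\|_\otimes\le1$ and $\|x'\|\le2q$, such that
\[
\big|\Tr[\delta'(\Theta\otimes\Xi)(x')]-\Tr[\delta\,(\Theta\otimes\id)(x)]\big|\le\eta
\]
for all channels $\Theta$ on $\cM_X$ and all channels $\Xi$ on $\cM_F$ supported on at most $\gamma|F|$ sites.
\end{lemma}
\begin{proof}
Subtracting $\tau_Xx$ changes neither the oscillations in $X$ nor the pairing, so we may assume $\|x\|\le2q$. Consider the affine functions $\Theta\mapsto\Tr[\delta(\Theta\otimes\id)(x)]$ on the channels of $\cM_X$, as $\cK$, $x$ and $\delta$ vary. They form a bounded subset of a finite-dimensional space, so finitely many of them are $\eta$-dense. At the price of the error $\eta$, we may therefore assume that $\dim\cK$ is bounded in terms of $d,q,\eta$.

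Let $w=\lfloor\gamma|F|\rfloor$. If $\gamma$ is small and $|F|$ is large, there is an isometry $\iota:\cK\to\cH_F$ such that $\iota^*O\iota$ is a scalar for every $O$ acting on at most $7w$ sites. For prime $d$ this follows from the quantum Gilbert--Varshamov bound \cite{KKKS}. For general $d$, take a tensor product over the prime factors.

Let $\mathcal C_k$ be the span of the spaces $O\iota\cK$, with $O$ acting on at most $k$ sites. As in \cite{KL}, the inner product $\langle O,O'\rangle=\iota^*O^*O'\iota$ identifies $\mathcal C_k$ with $\cK\otimes\mathcal S_k$ for $k\le3w$, where $\mathcal S_0\subset\mathcal S_1\subset\cdots$, through $O\iota\xi\mapsto\xi\otimes[O]$. Let $p_k$ be the projection onto $\mathcal S_k$, and put
\[
G=\frac1w\sum_{k=w}^{2w-1}p_k,\qquad x'=x\otimes G,\qquad\delta'=\iota\delta\iota^*,
\]
where $x'$ is extended by zero on $\cH_X\otimes\mathcal C_{3w}^\perp$. The Kraus operators of $\Xi$ map the code into $\mathcal C_w$, where $G=1$. Thus $\iota^*\Xi(y\otimes G)\iota=y$ for $y\in\cB(\cK)$, and the two pairings agree.

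Clearly $\osc_j(x')\le1$ for $j\in X$. A unitary $u$ at a site $j\in F$ maps $\mathcal C_k$ into $\mathcal C_{k+1}$, and so does $u^*$. Its compression to $\mathcal C_{3w}$ has the form $1\otimes\bar u$, where $\bar u$ is block tridiagonal with respect to the levels $\mathcal S_k\ominus\mathcal S_{k-1}$. The operator $G$ is scalar on each level and changes by at most $1/w$ between adjacent levels. Hence
\[
\|[u,x']\|=\|x\otimes[\bar u,G]\|\le4q/w.
\]
Averaging over $u$ gives $\osc_j(x')\le1$ once $w\ge4q$.
\end{proof}

\subsection{Quasi-local samplers}
\begin{proposition}\label{prop:B}
A Gibbs sampler that satisfies \textup{(B)} forgets locally.
\end{proposition}
\begin{proof}
Since (B) implies \eqref{eq:global}, we may assume that $n$ exceeds a suitable constant. We verify \eqref{eq:LC}. Telescoping the approximations $\Phi_a^r,\Phi_a^{r+1},\dots,\Phi_a^t$ and using \eqref{eq:loc}, we get
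\begin{equation}\label{eq:tail}
\|(\Phi_a-\Phi_a^r)x\|\le O(r^{-\infty})\,m+\zeta(t)\qquad(a\in B(i,t),\ 1\le r\le t).
\end{equation}
In the same way, $\|(\Phi_a-\Phi_a^r)y\|\le O(r^{-\infty})\|y\|_\otimes$ for all self-adjoint $y$. Fix a large constant $r$ and let $t\ge r$.

Suppose that $k=\dist(a,i)>r$. The support of $\Phi_a^{k-1}$ avoids $i$, so $\ell(\Phi_a)\ge-\|(\Phi_a-\Phi_a^{k-1})x\|$. We bound this norm by \eqref{eq:tail} if $k\le t$ and by $\zeta(k-1)$ otherwise. This gives
\[
\sum_{a\in S\setminus B(i,r)}\ell(\Phi_a)\ge-O(r^{-\infty})\,m-O(t^{-\infty}).
\]
Testing on a self-adjoint non-scalar unitary at the site $i$ shows that $\kappa_i(\Phi_a)\le\zeta(k-1)$. Therefore (B) yields $\sum_{a\in B(i,r)}\kappa_i(\Phi_a)\ge\kappa-O(r^{-\infty})$.

Now let $a\in B(i,r)$. Apply Lemma \ref{lem:code} to $x/m$ and $\delta$, with $X=B(i,2r)$, $F=V\setminus X$, $\cK=\cH_F$, $\Theta=\Phi_a^r$ and $\Xi=\id$. We obtain
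\[
m^{-1}\Tr(\delta\,\Phi_a^rx)\le\osc_i(\Phi_a^rx')+\eta\le1-\kappa_i(\Phi_a)+O(r^{-\infty})+\eta .
\]
With \eqref{eq:tail} this gives
\[
\ell(\Phi_a)\ge\big(\kappa_i(\Phi_a)-O(r^{-\infty})-\eta\big)m-\big(m-\osc_i(x)\big)-\zeta(t).
\]
Sum over $a$. If $r$ is large and then $\eta$ is small, we get \eqref{eq:LC} with $\kappa'=\kappa/2$ and $\Lambda=v(r)+\kappa$.
\end{proof}

\subsection{Heat-bath samplers}
Under (A), the contraction at $i$ could be caused by decoherence from distant updates. To rule this out we add rare block updates, which detect any sensitivity to local noise. Write $B_a=B(a,r_0)$, and let $\Phi_a'$ be the average of the product of the $E_b$, $b\in B_a$, in some order and in the reverse order. This channel is KMS-symmetric and supported in $B(a,2r_0)$.

\begin{lemma}\label{lem:ell}
There is a constant $c\in(0,1)$ such that $\Phi'_a-c\,\Theta$ is completely positive for every channel $\Theta$ supported in $B_a$. The Dirichlet form of $\Phi_a'$ is at most $|B_a|\,\cE_{B_a}$.
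\end{lemma}
\begin{proof}
We use the standard structure of the conditional expectation $E_b$. One has $\cH_V=\bigoplus_z\mathcal G_z\otimes\cK_z$, the commutant of $\cN_b$ is $\bigoplus_z1\otimes\cB(\cK_z)$, and $\sigma=\bigoplus_z\sigma_z\otimes\omega_z$ with states $\omega_z$. If $e^z_{pq}$ are matrix units of the commutant in an eigenbasis of $\omega_z$, the Kraus operators of $E_b$ are $\omega_{z,p}^{1/2}e^z_{pq}$.

The commutant lies in $\cM_{B_b}$. Hence $\sum_z\dim\cK_z\le d^{|B_b|}$, and $|\log(\omega_{z,p}/\omega_{z,q})|=\|[H,e^z_{pq}]\|$ is bounded by a constant. So all eigenvalues $\omega_{z,p}$ are bounded below by a positive constant. The commutant also contains $\cM_{\{b\}}$. Every unitary $u$ at the site $b$ is thus a combination of the Kraus operators with coefficients bounded in $\ell_2$. By the Cauchy--Schwarz inequality, $u^*(\cdot)u\le CE_b$ in the completely positive order, and therefore $\tau_{\{b\}}\le CE_b$. Multiplying over $b\in B_a$ gives $\tau_{B_a}\le C^{|B_a|}\Phi'_a$. Finally $\Theta\le d^{2|B_a|}\tau_{B_a}$, by comparing Choi matrices.

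For the second claim, let $P_1,P_2,\dots$ be the orthogonal projections $1-\sA_b$, $b\in B_a$, in the chosen order, and let $e_k=\|(1-P_k)\chi\|_2$. Then
\[
\langle\chi,(1-P_1P_2\cdots)\chi\rangle=\sum_k\big\langle(1-P_k)P_{k-1}\cdots P_1\chi,(1-P_k)\chi\big\rangle .
\]
The $k$-th term has modulus at most $(e_1+\dots+e_k)e_k$. The sum is thus at most $(\sum_ke_k)^2\le|B_a|\,\cE_{B_a}(\chi)$.
\end{proof}

\begin{proposition}\label{prop:A}
Assume \textup{(A)}. For a suitable constant $\eps>0$, the Gibbs sampler $\widetilde\Phi_a=(E_a+\eps\Phi_a')/(1+\eps)$ forgets locally. Its total Dirichlet form is at most a constant times that of $(E_a)$.
\end{proposition}
\begin{proof}
The last statement follows from Lemma \ref{lem:ell}. By \eqref{eq:loc} there is a constant $C_1\ge\kappa$ such that
\[
\sum_{a\in B(i,2r_0)}\big(\|x-E_ax\|+\|x-\Phi'_ax\|\big)\le C_1\max_{j\in B(i,4r_0)}\osc_j(x).
\]
For all other $a$, the supports of $E_a$ and $\Phi_a'$ avoid $i$. Put $\eps=\kappa/(8C_1)$. The average of the $\Phi'_a$ has curvature at least $-C_1/n$, so the average of the $\widetilde\Phi_a$ has curvature at least $\kappa/(2n)$. We may therefore assume that $n$ exceeds a suitable constant. By Lemma \ref{lem:max} and homogeneity, it is enough to prove that
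\begin{equation}\label{eq:goal}
\sum_{a\in S}\big(\ell(E_a)+\eps\,\ell(\Phi_a')\big)\ge\frac\kappa4-\Lambda\big(1-\osc_i(x)\big)
\end{equation}
for a constant $\Lambda$, whenever $t$ is large, $S\supset B(i,t)$ and $\osc_j(x)\le1$ for $j\in B(i,2t)$.

\smallskip\noindent\emph{Step 1: a shell with small loss.}
Consider the disjoint shells $\{a:r-r_0<\dist(a,i)\le r+r_0\}$, where $r=(2k+1)r_0$ and $1\le k\le k_0$. Choose the constant $k_0$ so that $k_0\eps c\kappa/8\ge C_1+\kappa$, and let $t\ge(2k_0+2)r_0$. If the sum of $\ell(\Phi_a')$ over every shell exceeds $c\kappa/8$, then \eqref{eq:goal} holds. Otherwise, fix $r$ for which this sum is at most $c\kappa/8$, and put $X=B(i,r)$.

Let $\bar E_a(y)=\tau_{V\setminus X}E_a(y)$ for $y\in\cM_X$. This is a channel on $\cM_X$ supported in $B_a\cap X$, which we extend to $\cM$ by tensoring with the identity. It equals $E_a$ if $B_a\subset X$, and it equals $\id$ if $B_a\cap X=\emptyset$. In the remaining case $a$ lies in the chosen shell. By Lemma \ref{lem:ell}, we can then write $\Phi'_a=c\bar E_a+(1-c)\Theta'$ with a channel $\Theta'$ whose support avoids $i$, so that $c\,\ell(\bar E_a)\le\ell(\Phi_a')$. Consequently
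\begin{equation}\label{eq:cut}
\sum_{a\in S}\big(\ell(E_a)+\eps\,\ell(\Phi_a')\big)\ge\sum_{a:B_a\subset X}\ell(E_a)-\frac\kappa8\ge\sum_{a\in V}\ell(\bar E_a)-\frac\kappa4 .
\end{equation}

\smallskip\noindent\emph{Step 2: using the curvature of $\cP$.}
Let $s>0$ be small. Apply Lemma \ref{lem:code} to $x,\delta$ with $\cK=\cH_{V\setminus X}$, $F=V\setminus B(i,r+2r_0)$ and $\eta=s^2$. On the sites outside $X\cup F$, extend $x'$ by the identity and $\delta'$ by the maximally mixed state. By \eqref{eq:global},
\[
\Tr(\delta'e^{s\cL_V}x')\le e^{-\kappa s}.
\]
We evaluate the left side in the Poisson representation. Take $s\le\gamma/(4v(r_0))$, and let $n$ be so large that $n\ge s^{-3}$ and $|F|\ge\max(n_0,n/2)$. Except with probability $O(s^2)$, there are at most $2sn$ gates (by Chebyshev's inequality), and at most one gate has its center in $B(i,r+3r_0)$. The gates then touch at most $\gamma|F|$ sites.

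If one of these gates $E_a$ touches $X$, it is supported outside $F$ and all the others are supported in $F$. The realization contributes $\Tr[\delta'(\bar E_a\otimes\Xi)(x')]$, with $\Xi$ as in Lemma \ref{lem:code}. If no gate touches $X$, it contributes $\Tr[\delta'(\id\otimes\Xi)(x')]$, where $\Xi$ is the compression of the product to $\cM_F$. The first case has probability $s+O(s^2)$ for each such $a$. Hence
\[
e^{-\kappa s}\ge\osc_i(x)-s\sum_{a\in V}\ell(\bar E_a)-C_2s^2,
\]
with a constant $C_2$ independent of $s$. For a small constant $s$ this reads
\[
\sum_{a\in V}\ell(\bar E_a)\ge\frac\kappa2-\frac1s\big(1-\osc_i(x)\big).
\]
Together with \eqref{eq:cut}, this is \eqref{eq:goal}.
\end{proof}

\section{From local forgetting to the logarithmic Sobolev inequality}\label{sec:LSI}
In this section the sampler is assumed to forget locally, and constants may depend on the bounds in that assumption.

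\begin{theorem}\label{thm:LSI}
A Gibbs sampler that forgets locally satisfies \eqref{eq:LSI} with a constant $\alpha>0$.
\end{theorem}

The proof needs three lemmas.

\subsection{Errors relative to the local energy}
The optimizer may have very small energy at every site. We therefore need error terms proportional to $M(\chi)=\max_j\cE_j(\chi)$.

\begin{lemma}\label{lem:rel}
For all $\chi\in L_2$:
\begin{itemize}
\item[(i)] $N_a(\chi)\le C\,M(\chi)^{1/2}$;
\item[(ii)] $\|[\sA_j,T_a]\chi\|_\mu\le O(\dist(a,j)^{-\infty})\,M(\chi)^{1/2}$ for $j\ne a$;
\item[(iii)] $\cE_a(e^{-t\sA_S}\chi)\le O(t^{-\infty})\,M(\chi)$ if $B(a,4t^2)\subset S\subset B(a,r)$, with integers $t\le r=t^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $S\supset B(a,4t^2)$. By local forgetting and \eqref{eq:loc} for the pair $\id,\Phi_a^t$, the map $e^{t\cL_S}(\id-\Phi_a)e^{t\cL_S}$ has norm $O(t^{-\infty})$. It is similar to the positive operator $e^{-t\sA_S}\sA_ae^{-t\sA_S}$, whose norm is its spectral radius. Hence
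\begin{equation}\label{eq:L2}
\cE_a(e^{-t\sA_S}\chi)\le O(t^{-\infty})\|\chi\|_2^2 .
\end{equation}

Now let $r\ge1$ be an integer and let $p$ be a semi-norm on $L_2$ such that
\[
p(\chi)\le\eta\|\chi\|_2,\qquad p(\chi)\le Cu\,\cE_{B(a,r)}(\chi)^{1/2}+O(u^{-\infty})\|\chi\|_2\quad(u\ge r),
\]
where $\eta\le C$. We claim that
\begin{equation}\label{eq:self}
p(\chi)\le\big(\eta\,r^{O(1)}+O(r^{-\infty})\big)M(\chi)^{1/2}.
\end{equation}
Put $u_0=r$, $u_{k+1}=5u_k^2$ and $G_k=\exp(-u_k\sA_{B(a,u_{k+1})})$. By \eqref{eq:L2} and the spectral theorem,
\[
\cE_{B(a,u_k)}(G_k\chi)\le O(u_k^{-\infty})\|\chi\|_2^2,\qquad
\|(1-G_k)\chi\|_2^2\le u_k\,\cE_{B(a,u_{k+1})}(\chi).
\]
These give $\|(1-G_l)G_k\|=O(u_k^{-\infty})$ for $l<k$. Thus $\|G_0\cdots G_k-G_k\|=O(u_k^{-\infty})$, and so $p(G_0\cdots G_k\chi)\le O(u_k^{-\infty})\|\chi\|_2$. They also give $\|(1-G_k)\chi\|_2\le u_k^{O(1)}M(\chi)^{1/2}$. Apply $p$ to the identity
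\[
\chi=(1-G_0)\chi+\sum_{k<m}G_0\cdots G_k(1-G_{k+1})\chi+G_0\cdots G_m\chi
\]
and let $m\to\infty$. Since $\sum_kO(u_k^{-\infty})u_{k+1}^{O(1)}=O(r^{-\infty})$, we obtain \eqref{eq:self}.

For (i), take $p=N_a$ and $r=1$, using Lemma \ref{lem:grad}(iii). For (ii), take $p(\chi)=\|[\sA_j,T_a]\chi\|_\mu$ and $r=\dist(a,j)$, using Lemma \ref{lem:grad}(ii) and
\begin{equation}\label{eq:comm}
\|[\sA_j,T_a]\chi\|_\mu\le\|\sA_j\|\,\|T_a\chi\|_\mu+\|T_a\|\,\|\sA_j\chi\|_2\le2\cE_a(\chi)^{1/2}+2\cE_j(\chi)^{1/2}.
\end{equation}
For (iii), take $p(\chi)=\cE_a(e^{-t\sA_S}\chi)^{1/2}$. This is at most $\cE_S(\chi)^{1/2}$, and $\eta=O(t^{-\infty})$ by \eqref{eq:L2}.
\end{proof}

\subsection{Removing the energy from a ball}
The next lemma is a surface-to-volume argument in the spirit of Dobrushin and Shlosman, applied to the Dirichlet form.

\begin{lemma}\label{lem:cool}
For every $r\ge1$ and $\eps>0$ there is $C(r,\eps)$, independent of $n$, with the following property. For every ball $B$ of radius at most $r$ and every state $\omega$, there is a state $\omega'$ with
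\[
\cI_V(\omega')\le\cI_{V\setminus B}(\omega)+\eps,\qquad D(\omega\|\sigma)\le D(\omega'\|\sigma)+C(r,\eps).
\]
\end{lemma}
\begin{proof}
Let $t\ge r$ be a large integer. For $S\subset V$, let $\Psi_S$ be the trace adjoint of $\exp\big(t\sum_{a\in S}(\Phi_a^t-\id)\big)$. It acts within distance $t$ of $S$. On states it differs from $e^{t\cL_S^\dagger}$ by at most $t|S|\zeta(t)$ in trace norm. Put $R=16t^2v(2t)$.

\smallskip\noindent\emph{Step 1.} We show that for all $S$, $j$ and $\omega$,
\begin{equation}\label{eq:prop}
\cI_j(\Psi_S\omega)\le t^{O(1)}\,\cI_{B(j,R)}(\omega)+O(t^{-\infty}).
\end{equation}
Use the Poisson representation of $\Psi_S$. A \emph{chain} is a time-ordered sequence of gates in which successive centers are within distance $2t$, and the last center is within distance $2t$ of $j$. Call a gate \emph{relevant} if it starts a chain. An irrelevant gate acts outside $B(j,t)$ and commutes with every later relevant gate. So we may apply all relevant gates first. Let $\Xi$ be their product, acting on states. By Lemma \ref{lem:I}(i) and (ii),
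\[
\cI_j(\Psi_S\omega)\le\mathbb E\,\cI_j(\Xi\omega)+O(t^{-\infty})\le2\cI_j(\omega)+4\,\mathbb E\,h(\omega,\Xi\omega)^2+O(t^{-\infty}).
\]
The expected number of chains of length $m=8tv(2t)$ is at most $(tv(2t))^m/m!\le e^{-t}$. If there is none, all relevant gates have their centers in $B(j,R)$. Let $n_a$ be the number of gates at $a$. The triangle inequality and the contractivity of $h$ then give
\[
h(\omega,\Xi\omega)\le\sum_{a\in B(j,R)}n_a\,h\big(\omega,(\Phi_a^t)^\dagger\omega\big).
\]
By Lemmas \ref{lem:I}(iii) and \ref{lem:grad}(iii), the distance in the term $a$ is at most $Ct\,\cI_a(\omega)^{1/2}+O(t^{-\infty})$. Since $\mathbb E\,n_a^2\le2t^2$ and $h^2\le2$, we get \eqref{eq:prop}.

\smallskip\noindent\emph{Step 2.} We show that
\begin{equation}\label{eq:int}
\cI_j(\Psi_S\omega)=O(t^{-\infty})\qquad\text{if }B(j,3R)\subset S\text{ and }|S|=t^{O(1)}.
\end{equation}
Let $X=B(j,2R)$, and let $\widetilde\omega=\sigma_X\otimes\omega_{V\setminus X}$ be the product of the indicated marginals. The states $\omega$ and $\widetilde\omega$ agree on $\cM_{V\setminus X}$. For $y=e^{t\cL_S}x$, local forgetting gives $\|y-\tau_Xy\|\le O(t^{-\infty})\|x\|$. Hence $\|\Psi_S\omega-\Psi_S\widetilde\omega\|_1=O(t^{-\infty})$. Since $\cI_j$ is $4$-Lipschitz for $h$, it suffices to treat $\widetilde\omega$. This state is the image of $\sigma$ under a channel supported outside $X$. By Lemma \ref{lem:I}(ii), $\cI_{B(j,R)}(\widetilde\omega)=O(t^{-\infty})$, and \eqref{eq:prop} gives \eqref{eq:int}.

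\smallskip\noindent\emph{Step 3.} Write $B=B(o,r')$, $\varrho_k=r'+7Rk$ and $s_k=\cI_{B(o,\varrho_k)\setminus B}(\omega)$. For an integer $k=t^{O(1)}$, take $S=B(o,\varrho_k+4R)$ and $\omega'=\Psi_S\omega$. We estimate $\cI_j(\omega')$ in three ranges.
\begin{itemize}
\item If $\dist(o,j)\le\varrho_k+R$, we use \eqref{eq:int}.
\item If $\varrho_k+R<\dist(o,j)\le\varrho_k+6R$, we use \eqref{eq:prop}. Here $B(j,R)\subset B(o,\varrho_{k+1})\setminus B(o,\varrho_k)$.
\item Otherwise $\dist(j,S)>2R$, and Lemma \ref{lem:I}(ii) gives $\cI_j(\omega')\le\cI_j(\omega)+O(\dist(j,S)^{-\infty})$.
\end{itemize}
By polynomial growth the errors add up to $O(t^{-\infty})$. So there is an integer $K=t^{O(1)}$, independent of $k$, such that
\[
\cI_V(\omega')\le\cI_{V\setminus B}(\omega)-s_k+K(s_{k+1}-s_k)+O(t^{-\infty}).
\]
For large $t$, some $k<Kt$ satisfies $K(s_{k+1}-s_k)\le s_k+\eps/2$. Indeed, otherwise $s_{Kt}+\eps/2\ge(1+1/K)^{Kt}\eps/2\ge2^t\eps/2$, whereas $s_{Kt}\le2v(\varrho_{Kt})=t^{O(1)}$. Fix $t$ large in terms of $r$ and $\eps$, and take this $k$. The first inequality follows.

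The states $\omega$ and $\omega'$ agree outside a set $Z$ of size $t^{O(1)}$. Their entropies therefore differ by at most $2|Z|\log d$, and their expectations of $H$ by at most $2J|Z|v(r_0)$. This gives the second inequality.
\end{proof}

\subsection{A chain rule for the entropy}
For $\|\chi\|_2=1$ put
\[
\Ent(\chi)=\tfrac12D(\chi\chi^*\|\sigma)+\tfrac12D(\chi^*\chi\|\sigma),
\]
and extend $\Ent$ to be homogeneous of degree two. Let $\Ent(T_a\phi)$ be the sum of $\Ent$ over the components of $Q_a(s)\phi$, integrated against $\mu$. For $\phi\ge0$ write
\[
\dot\phi=\phi\log\phi^2-\tfrac12\{\log\sigma,\phi\},
\]
where $\{\cdot,\cdot\}$ is the anticommutator.

\begin{lemma}\label{lem:chain}
If $\phi=\sqrt\rho$ for a state $\rho$, then $\langle\sA_a\phi,\dot\phi\rangle\le\Ent(T_a\phi)+C\,M(\phi)$.
\end{lemma}
\begin{proof}
By continuity we may take $\rho$ faithful. We use an eigenbasis of $\rho$, with eigenvalues $\rho_1\ge\rho_2\ge\cdots$, and write $\phi_p=\sqrt{\rho_p}$.

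\smallskip\noindent\emph{Step 1.} For every matrix $Y$ with $\|Y\|_2=1$,
\begin{equation}\label{eq:rank}
\sum_{p,q}|Y_{pq}|^2\log\max(\rho_p,\rho_q)\le\Tr(YY^*\log YY^*)+\log2 .
\end{equation}
To see this, let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $YY^*$. The part of $Y$ with $\min(p,q)\le m$ has rank at most $2m$. By the Eckart--Young theorem, $\sum_{k>2m}\lambda_k\le\sum_{\min(p,q)>m}|Y_{pq}|^2$ for every $m$. Summation by parts bounds the left side of \eqref{eq:rank} by $\sum_k\lambda_k\log\rho_{\lceil k/2\rceil}$. Since $\sum_k\frac12\rho_{\lceil k/2\rceil}\le1$, this is at most $\sum_k\lambda_k\log\lambda_k+\log2$.

\smallskip\noindent\emph{Step 2.} Fix a Kraus operator $K$ of $\Phi_a$, and let $Q(s)$ be the corresponding component of $Q_a(s)$. Put
\[
Y(s)=Q(s)\phi,\qquad Z(s)=Q(s)\dot\phi+\tfrac12\{\log\sigma,Y(s)\}.
\]
Decompose $K=\sum_\nu K^\nu$ with $[\log\sigma,K^\nu]=\nu K^\nu$. Then $Q(s)\chi=\sum_\nu e^{i\nu s}(K^\nu\chi-e^{-\nu/2}\chi K^\nu)$, and therefore
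\begin{align*}
Y_{pq}(s)&=\sum_\nu e^{i\nu s}K^\nu_{pq}\big(\phi_q-e^{-\nu/2}\phi_p\big),\\
Z_{pq}(s)&=\sum_\nu e^{i\nu s}K^\nu_{pq}\Big(\phi_q\big(\log\rho_q+\tfrac\nu2\big)-e^{-\nu/2}\phi_p\big(\log\rho_p-\tfrac\nu2\big)\Big).
\end{align*}
Let $f(u)=u\coth(u/2)$ and $u_{pq}=\log(\phi_q/\phi_p)$. The term $\nu$ of $Z_{pq}$ equals the term $\nu$ of $Y_{pq}$ multiplied by
\[
\log(\phi_p\phi_q)+f\big(u_{pq}+\tfrac\nu2\big).
\]
We have $f(u)\le|u|+2$, and $f'$ is bounded. The function $f''$ is analytic and decays exponentially in the strip $|\operatorname{Im}u|\le\pi$. Hence $f''(u)=\int e^{iuy}b(y)\,dy$ with $|b(y)|\le Ce^{-\pi|y|}$. Taylor's formula in $\nu$ now gives
\begin{align*}
Z_{pq}(s)={}&\big(\log(\phi_p\phi_q)+f(u_{pq})\big)Y_{pq}(s)-\tfrac i2f'(u_{pq})Y_{pq}'(s)\\
&-\frac14\int_0^1\!\!\int(1-\theta)\,e^{iu_{pq}y}\,b(y)\,Y_{pq}''\big(s+\tfrac{\theta y}2\big)\,dy\,d\theta .
\end{align*}
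The coefficient of $Y_{pq}(s)$ is at most $\log\max(\rho_p,\rho_q)+2$. Translation by $\theta y/2$ has norm at most $e^{\pi|y|/2}$ on $L_2(\mu)$. So the last two terms form a matrix-valued function of norm at most $C(\|Y'\|_\mu+\|Y''\|_\mu)$. Pairing with $Y$ and using \eqref{eq:rank}, we get
\[
\int\re\langle Q(s)\phi,Q(s)\dot\phi\rangle\,d\mu\le\int\Ent(Y(s))\,d\mu+C\|Y\|_\mu\big(\|Y\|_\mu+\|Y'\|_\mu+\|Y''\|_\mu\big).
\]
Sum over the Kraus operators. By Lemma \ref{lem:grad}(i), the left side becomes $\langle\sA_a\phi,\dot\phi\rangle$. The error is at most $C(\cE_a(\phi)+N_a(\phi)^2)$, and Lemma \ref{lem:rel}(i) finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:LSI}}
Suppose that \eqref{eq:LSI} fails for some $\alpha>0$. We show that $\alpha$ is at least a positive constant. Let $\rho$ attain the minimum
\[
-g=\min_\omega\big(\cI_V(\omega)-\alpha D(\omega\|\sigma)\big)<0,
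\]
and put $\phi=\sqrt\rho$ and $M=M(\phi)$. Then $M>0$. Otherwise $\sigma^{-1/4}\phi\sigma^{-1/4}$ would be fixed by $e^{t\cL_V}$, hence scalar by local forgetting, and we would have $\rho=\sigma$ and $g=0$.

By Lemma \ref{lem:I}(i), $\phi$ minimizes $\cE_V(\chi)-\alpha\Tr\chi^2(\log\chi^2-\log\sigma)$ over all self-adjoint $\chi$ with $\|\chi\|_2=1$. This functional is $C^1$, because $s^2\log s^2$ is. Its Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\sA_V\phi=\alpha\dot\phi-g\phi ,
\end{equation}
where the multiplier is found by pairing with $\phi$. As in Knabe's argument for spectral gaps \cite{Kna}, we estimate $\|\sA_B\phi\|_2^2$ for a ball $B$ from both sides.

\smallskip\noindent\emph{Choice of the ball.}
Let $t$ be a large integer, $R=4t^2$ and $K=12t\,v(R)$. Pick a site $o$ with $\cE_o(\phi)=M$. For $k\ge0$ put
\[
B^-=B(o,2kR),\qquad B=B(o,(2k+1)R),\qquad\Sigma=B(o,(2k+2)R)\setminus B^-.
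\]
Some $k<Kt$ satisfies
\begin{equation}\label{eq:shell}
K\,\cE_\Sigma(\phi)\le\cE_{B^-}(\phi).
\end{equation}
Otherwise the energy of $\phi$ in $B(o,2RKt)$ would be at least $2^tM$, while it is at most $t^{O(1)}M$. We fix this $k$. The radius of $B$ is at most $2RKt=t^{O(1)}$.

\smallskip\noindent\emph{Lower bound.}
Split $\phi=(1-e^{-t\sA_B})\phi+e^{-t\sA_B}\phi$. The inequality $\lambda(1-e^{-t\lambda})^2\le t\lambda^2$ and Lemma \ref{lem:rel}(iii) give
\begin{equation}\label{eq:low}
\cE_{B^-}(\phi)\le2t\,\|\sA_B\phi\|_2^2+O(t^{-\infty})M .
\end{equation}

\smallskip\noindent\emph{Upper bound.}
Let $\eps>0$ and $C'=C(2RKt,\eps)$. For any state $\omega$, apply the definition of $g$ to the state $\omega'$ of Lemma \ref{lem:cool}. This gives $\alpha D(\omega\|\sigma)\le\cI_{V\setminus B}(\omega)+g+\eps+C'\alpha$. By Lemma \ref{lem:I}(i),
\[
\alpha\Ent(\chi)\le\cE_{V\setminus B}(\chi)+(g+\eps+C'\alpha)\|\chi\|_2^2\qquad\text{for all }\chi\in L_2 .
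\]
Pair \eqref{eq:EL} with $\sA_a\phi$, use Lemma \ref{lem:chain}, and apply the last inequality to the components of $T_a\phi$. Since $\|T_a\phi\|_\mu^2=\cE_a(\phi)\le M$, the terms containing $g$ cancel, and
\[
\langle\sA_a\phi,\sA_V\phi\rangle\le\sum_{j\notin B}\langle T_a\phi,\sA_jT_a\phi\rangle+(\eps+C''\alpha)M,
\]
where $C''$ depends only on $t$, $\eps$ and constants. Subtract $\langle\sA_a\phi,\sA_j\phi\rangle=\langle T_a\phi,T_a\sA_j\phi\rangle$ for each $j\notin B$, and sum over $a\in B$:
\[
\|\sA_B\phi\|_2^2\le\sum_{a\in B,\ j\notin B}\langle T_a\phi,[\sA_j,T_a]\phi\rangle+|B|(\eps+C''\alpha)M .
\]
By Lemma \ref{lem:rel}(ii), the pairs with $\dist(a,j)>R$ contribute $O(t^{-\infty})M$. In each of the other pairs both sites lie in $\Sigma$, and \eqref{eq:comm} bounds the term by $3\cE_a(\phi)+\cE_j(\phi)$. Therefore
\begin{equation}\label{eq:up}
\|\sA_B\phi\|_2^2\le3v(R)\,\cE_\Sigma(\phi)+O(t^{-\infty})M+|B|(\eps+C''\alpha)M .
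\end{equation}

\smallskip\noindent\emph{Conclusion.}
Insert \eqref{eq:up} in \eqref{eq:low}. By \eqref{eq:shell}, the shell term is at most $\frac12\cE_{B^-}(\phi)$. Since $\cE_{B^-}(\phi)\ge M>0$, we obtain
\[
\frac12\le O(t^{-\infty})+2t\,v(2RKt)\,(\eps+C''\alpha).
\]
Fix the constant $t$ so that the first term is at most $\frac18$, and then fix $\eps$ so that $2t\,v(2RKt)\,\eps\le\frac18$. Now $C''$ is a constant, and $\alpha\ge\big(8t\,v(2RKt)\,C''\big)^{-1}$. Hence \eqref{eq:LSI} holds for every smaller $\alpha$. This proves Theorem \ref{thm:LSI}, and with it Theorem \ref{thm:main}.\qed

\section{Examples and applications}\label{sec:ex}
\subsection{Commuting Hamiltonians}
Suppose that the $h_i$ commute. Then the algebra generated by $\sigma^{is}\cM_{\{a\}}\sigma^{-is}$, $s\in\mathbb R$, is supported within distance $2r_0$ of $a$. Its commutant $\cN_a$ is invariant under the modular group. By Takesaki's theorem it is the range of a $\sigma$-preserving conditional expectation $E_a$, and these maps form a heat-bath sampler of range $2r_0$. Whenever its curvature is of order $1/n$, Corollary \ref{cor:ent} upgrades \eqref{eq:GR} to \eqref{eq:AT}. The interactions need not be two-local or of stabilizer type.

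\subsection{Block dynamics for non-commuting Hamiltonians}
Rouz\'e and Stilck Fran\c ca \cite{RF} consider generators $\sum_Xw_X(\Phi_X-\id)$, indexed by blocks $X$. Their influence of a site $i$ under $\Phi_X$ equals $1-\kappa_i(\Phi_X)$, by duality. Their Dobrushin--Shlosman condition is thus
\begin{equation}\label{eq:DS}
\sum_Xw_X\,\kappa_i(\Phi_X)\ge\kappa>0\qquad(i\in V).
\end{equation}

\begin{corollary}\label{cor:DS}
Suppose that the blocks have bounded diameter and bounded rates, and that each $\Phi_X$ is KMS-symmetric and quasi-local around $X$, with tails that decay faster than every power. If \eqref{eq:DS} holds, then $\sum_Xw_X(\Phi_X-\id)$ satisfies a logarithmic Sobolev inequality, and it contracts the relative entropy exponentially, with constants independent of $n$.
\end{corollary}
\begin{proof}
Assign each block to one of its sites, and let $\lambda$ bound the total rate assigned to a site. The channels $\Phi_a=\id+\lambda^{-1}\sum_{X\mapsto a}w_X(\Phi_X-\id)$ form a Gibbs sampler. Since $\kappa_i$ is concave and $\kappa_i(\id)=0$, they satisfy (B) with $\kappa/\lambda$. Apply Theorem \ref{thm:main} and Corollary \ref{cor:ent}.
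\end{proof}

The smoothed heat-bath updates of \cite{RF} are KMS-symmetric and quasi-local. It is shown there that, for classical lattice Hamiltonians with bounded interactions and uniform strong spatial mixing, they satisfy \eqref{eq:DS} with parameters independent of $n$. It is also shown that this persists under arbitrary finite-range quantum perturbations of small local norm. Corollary \ref{cor:DS} therefore gives size-independent logarithmic Sobolev inequalities for these models. One example from \cite{RF} is the two-dimensional Ising model in a weak transverse field, at a temperature where the single-site Dobrushin condition fails.

For spin chains at any temperature, Kim \cite{Kim} shows that the Petz heat-bath updates of intervals are quasi-local. He also shows that their influence is zero inside the interval and at most $1+\eta(r)$ at distance $r$ from it, where $\eta$ decays exponentially, uniformly in the length. So \eqref{eq:DS} holds for long intervals of constant length, and Corollary \ref{cor:DS} applies to this sampler as well.

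\begin{rem}
The dependence of $\alpha$ in \eqref{eq:LSI} on $J$ cannot be removed. For a single site and $E(x)=\Tr(\sigma x)1$, the curvature is $1$, while $\alpha\le1/\log\|\sigma^{-1}\|$. Our constant is not explicit, because Lemma \ref{lem:code} uses compactness. Two questions remain open. We do not know whether, for general quasi-local samplers, (B) can be weakened to a curvature bound on $\cP$ alone, as it can for heat-bath samplers. We also do not know whether polynomial growth can be weakened to bounded degree.
\end{rem}

\end{document}
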